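\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\TT{\mathbb{T}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\p{\partial}
\def\g{\gamma}
\def\w{\mathbf{w}}
\def\bv{\mathbf{v}}
\def\G{\mathcal{G}}
\def\L{\mathcal{L}}
\numberwithin{equation}{section}

\begin{document}

\title{Illposedness of SQG patches in H\"older spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Euler vortex patches keep their $C^{1,\delta}$ regularity for all time. We prove that for the SQG equation, and for every $\alpha$-SQG equation with $0<\alpha<1$, the patch problem is illposed in every H\"older space $C^s$ with $s>1$ and in every Sobolev space $W^{s,p}$ with $p\neq2$ and $s>1+1/p$. A generic domain in such a class has no patch solution in that class on any time interval. Earlier results required $\alpha<1/2$ and were confined to $C^{2,\delta}$ and $W^{2,p}$. We also determine the exact loss: for $k\geq5$, a $C^k$ patch stays in $C^{k-\min\{\alpha,1/2\}}$ for a short time, and generically in no better H\"older class. The mechanism is the focusing of a linear dispersive term in the equation for the normal displacement of the boundary.
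\end{abstract}

\maketitle

\section{Introduction}

\subsection{SQG patches}

For $0<\alpha<1$, the $\alpha$-SQG equation in the plane is
\begin{equation}\label{eq:sqg}
\p_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp\psi,\qquad \psi=|\cdot|^{-2\alpha}*\theta ,
\end{equation}
where $\nabla^\perp=(-\p_2,\p_1)$. The stream function $\psi$ is a constant multiple of $(-\Delta)^{\alpha-1}\theta$. The value $\alpha=\frac12$ gives the surface quasi-geostrophic (SQG) equation, and the endpoint $\alpha=0$ corresponds to 2D Euler.

A patch is a weak solution $\theta=\chi_{\Omega(t)}$ with $\Omega(t)$ a bounded Jordan domain. For SQG it models a sharp temperature front. If the boundary is regular enough and is parametrized counterclockwise by $\g(t,x)$, $x\in\TT=\RR/2\pi\ZZ$, then it moves according to
\begin{equation}\tag{CDE}\label{eq:CDE}
\p_t\g(x)=\int_{-\pi}^{\pi}\frac{\p_x\g(x)-\p_x\g(x+y)}{|\g(x)-\g(x+y)|^{2\alpha}}\,dy ,
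\end{equation}
up to a tangential velocity that only changes the parametrization.

H\"older spaces are the classical setting for Euler patches. For $\alpha>0$, in contrast, the existence theory in finite regularity is based on $L^2$. We show that this restriction cannot be removed in any space that embeds in a H\"older class above $C^1$ and belongs to the scale $W^{s,p}$, and we measure how much regularity is lost.

\subsection{Historical development}

Chemin \cite{Che} and Bertozzi and Constantin \cite{BC} proved that Euler patches are globally wellposed in $C^{k,\delta}$ for $k\geq1$ and $0<\delta<1$. For SQG, local existence of smooth fronts is due to Rodrigo \cite{Rod}. Sobolev patches were constructed by Gancedo \cite{Gan} for $\alpha\leq\frac12$ and by Chae, Constantin, C\'ordoba, Gancedo and Wu \cite{CCCGW} for $\alpha>\frac12$. The required regularity was lowered in \cite{GP,GNP}, and Chen and Sun \cite{CS} recently reached $H^2$ for SQG. See \cite{CCG} for uniqueness and \cite{HS,AA} for fronts that are graphs over a line.

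Illposedness for patches begins with Kiselev and Luo \cite{KL1}. They observed that, in intrinsic variables, the evolution of an Euler patch is linear and dispersive to top order: the curvature is driven by its Hilbert transform. Since the resulting group is unbounded on $L^\infty$, Euler patches are illposed in $C^2$. This observation is the starting point of the present paper.

The closest earlier result is their sequel \cite{KL2}. For $0<\alpha<\frac12$, it proves strong illposedness in $C^{2,\delta}$, $0\leq\delta<1$, and in $W^{2,p}$ for $p\neq2$, $p>1/(1-2\alpha)$. This is still the range recorded in the recent overview \cite[Table 1]{CS}. It excludes the SQG equation. It also excludes, for every $\alpha$, the class $C^{1,\delta}$ of the Euler theory, where no local existence theorem is available. The illposedness results for continuous solutions of SQG, such as \cite{CMZ}, do not apply to patches. To our knowledge the following has remained open:
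\begin{center}
\emph{Is the SQG patch problem wellposed in any H\"older space?\\ Is the $\alpha$-SQG patch problem wellposed in $C^{1,\delta}$ for any $\alpha>0$?}
\end{center}
We answer both questions in the negative.

\subsection{Main results}

We write $W^{s,p}$, $1\leq p\leq\infty$, for the Sobolev--Slobodeckij spaces on $\TT$. For noninteger $s$, $W^{s,\infty}$ is the H\"older space $C^s$. The arc-chord constant of a curve is
$$
\Gamma(\g)=\sup_{x\neq x'}\frac{|x-x'|}{|\g(x)-\g(x')|}.
$$

\begin{definition}\label{def:sol}
Let $\sigma>1+1/p$. Denote by $\mathcal D^M_{\sigma,p}$ the set of Jordan domains whose boundary has a counterclockwise parametrization $\g$ with $\|\g\|_{W^{\sigma,p}}\leq M$ and $\Gamma(\g)\leq M$. A family $\Omega(t)$ is a $W^{\sigma,p}$ patch solution on $[0,T]$ if
\begin{itemize}
\item $\chi_{\Omega(t)}$ belongs to $C([0,T];L^1(\RR^2))$ and solves \eqref{eq:sqg} in the sense of distributions;
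\item there is $M$ such that $\Omega(t)\in\mathcal D^M_{\sigma,p}$ for all $t\in[0,T]$.
\end{itemize}
\end{definition}

The velocity of such a patch is locally integrable, so the definition makes sense for all $0<\alpha<1$. No flow map or Lagrangian parametrization is assumed.

Our first result bounds the loss of H\"older regularity from above.

\begin{theorem}\label{thm:exist}
Let $0<\alpha<1$ and let $k\geq5$ be an integer. Every $C^k$ Jordan domain is the initial datum of a $C^{k-\min\{\alpha,1/2\}}$ patch solution on some interval $[0,T]$, $T>0$.
\end{theorem}

For $\alpha\geq\frac12$ this follows at once from the $H^k$ theory. For $\alpha<\frac12$ it improves on the Sobolev embedding.

For the main result, let $\mathcal X^{s,p}$ be the set of counterclockwise curves with $\Gamma<\infty$ in the closure of $C^\infty$ in $W^{s,p}$, where $s>1+1/p$. For example, $\mathcal X^{k,\infty}$ consists of the embedded $C^k$ curves. The set $\mathcal X^{s,p}$ is open in a Banach space, so the complement of a meager subset is dense. A property is \emph{generic} if it holds outside a meager subset.

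\begin{theorem}\label{thm:ill}
Let $0<\alpha<1$, $1\leq p\leq\infty$, $p\neq2$, and $1+1/p<\sigma\leq s$. Put $\nu=s-1$ if $p>2$ and $\nu=\sigma-1$ if $p<2$, and let
$$
d_*=\min\{2\alpha,\nu\}\ \text{ if }\alpha\leq\tfrac12,\qquad d_*=\min\{1,\tfrac23\nu\}\ \text{ if }\alpha>\tfrac12 .
$$
Suppose that
\begin{equation}\label{eq:gap}
s-\sigma<\Big|\frac12-\frac1p\Big|\,d_* .
\end{equation}
Then for generic $\g_0\in\mathcal X^{s,p}$, the domain enclosed by $\g_0$ is not the initial datum of a $W^{\sigma,p}$ patch solution on any interval $[0,T]$, $T>0$.
\end{theorem}

Condition \eqref{eq:gap} always holds for $\sigma=s$. Taking $p=\infty$ and countably many values of $\sigma$, we obtain the following.

\begin{corollary}\label{cor:holder}
\hfill
\begin{enumerate}
\item Let $0<\alpha\leq\frac12$ and $s>1$. A generic domain in $\mathcal X^{s,\infty}$ has no $C^\sigma$ patch solution, on any time interval, for any $\sigma>s-\min\{\alpha,\frac{s-1}2\}$.
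\item Let $0<\alpha<1$ and let $k\geq5$ be an integer. A generic $C^k$ domain has a local $C^\sigma$ patch solution, $\sigma>1$, if and only if $\sigma\leq k-\min\{\alpha,\frac12\}$.
\end{enumerate}
\end{corollary}

\begin{remark}
\hfill
\begin{enumerate}
\item For SQG and $0<\delta<1$, part (1) gives a dense set of $C^{1,\delta}$ domains that have no $C^{1,\delta'}$ solution for any $\delta'>\delta/2$.
\item For SQG, part (2) holds for all $k\geq2$, by the $H^k$ existence results of \cite{Gan,CS}. A generic $C^2$ patch therefore evolves in $C^{1,1/2}$ and in no better H\"older class.
\item The loss tends to zero as $\alpha\to0$. This agrees with the Euler case, where only endpoint spaces fail \cite{KL1}.
\item We do not claim that \eqref{eq:gap} is optimal when $d_*$ is limited by $\nu$. The case $s\leq1+1/p$ is not treated.
\end{enumerate}
\end{remark}

\subsection{Outline of the proof}

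Following the idea of \cite{KL1}, we look for geometric variables in which the dominant term is linear. We use the arc-length of a smooth reference curve and the normal displacement $w$ from that curve. The equation becomes
\begin{equation}\label{eq:schematic}
\p_tw+U(t,x)\p_xw+ic(t)\,\omega(D)w=\text{bounded linear terms}+\text{nonlinear terms},
\end{equation}
where $\omega''(K)\approx-K^{2\alpha-2}$ for large $K$. For SQG, $\omega(K)$ behaves like $-K\log K$. Such groups lose derivatives in $L^p$ when $p\neq2$, see \cite{Miy}, and the underlying focusing effect is that of dispersive blowup \cite{BS}.

In \cite{KL1} the nonlinear terms are controlled by the regularity of the solution. This is not possible for a $C^{1,\delta}$ patch, so we proceed differently. The data with a solution obeying a given bound form a closed set. By Baire's theorem it is enough to show that this set has empty interior, so we may work near a smooth domain. Category arguments were used for long-time growth in the Euler equation in \cite{DEJ}.

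Near a smooth domain we build an approximate solution from wave packets, in the spirit of \cite{CF}. The packets have frequency about $N$. They are spread out at one end of a short time interval and meet in phase at the other.

Finally we compare this wave with a hypothetical rough solution. The equation for $w$ is Hamiltonian, as is known for flat fronts \cite{HS}. This allows an $L^2$ estimate of relative entropy type \cite{Daf} in which all second derivatives fall on the approximate solution. The rough solution must then follow the wave, which contradicts its bound.

\subsection{Organization of the paper}
\begin{enumerate}
\item Section \ref{sec:eq} derives the equation for the normal displacement.
\item Section \ref{sec:exist} proves Theorem \ref{thm:exist}.
\item Section \ref{sec:linear} isolates the linear dispersion and constructs the focusing wave.
\item Section \ref{sec:ill} proves the stability estimate and Theorem \ref{thm:ill}. It does not depend on Section \ref{sec:exist} or on any existence theorem.
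\end{enumerate}

\section{The patch equation in normal coordinates}\label{sec:eq}

\subsection{Preliminaries}

From now on $\beta=2\alpha\in(0,2)$. We write $\|\cdot\|_q$ for the norm of $L^q(\TT)$, $\langle y\rangle=(1+y^2)^{1/2}$, $a\wedge b=a_1b_2-a_2b_1$, and
$$
\Delta_yw(x)=\frac{w(x+y)-w(x)}{y}.
$$
Integrals in $y$ are over $[-\pi,\pi]$. We fix an even cutoff $\rho\in C_c^\infty(-\pi,\pi)$ equal to $1$ near $0$.

We use the following standard facts for $\sigma>1+1/p$.
\begin{itemize}
\item[(F1)] $W^{\sigma,p}$ embeds compactly in $C^1$. It embeds in $H^r$ for $r<r_0:=\sigma-(\frac1p-\frac12)_+$. If $\sigma\notin\ZZ$, its closed balls are closed in $C^1$.
\item[(F2)] $W^{\sigma,p}$ is an algebra, stable under smooth superposition. If $h$ is a diffeomorphism of $\TT$, bounded in $W^{\sigma,p}$ and with $h'$ bounded below, then $f\mapsto f\circ h^{-1}$ is bounded on $W^{\sigma,p}$. The last claim follows by induction from $(f\circ h^{-1})'=(f'/h')\circ h^{-1}$.
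\item[(F3)] If $\phi$ has spectrum in $N/2\leq|n|\leq3N$, then $\|\phi\|_{W^{s,q}}\lesssim N^s\|\phi\|_q$ and $|\int w\phi|\lesssim N^{-\sigma}\|w\|_{W^{\sigma,p}}\|\phi\|_{p'}$.
\end{itemize}

The stream function of a $C^1$ domain is continuous and lies in $W^{1,1}_{\rm loc}$. By Stokes' formula, the weak form of \eqref{eq:sqg} is
\begin{equation}\label{eq:weak}
\int_{\Omega(t)}\varphi\,\Big|_{t=t_1}^{t=t_2}=\int_{t_1}^{t_2}\Big(\int_{\Omega(t)}\p_t\varphi+\oint_{\p\Omega(t)}\psi\,d\varphi\Big)dt
\end{equation}
for all smooth $\varphi$. For a regular family of curves this says that
\begin{equation}\label{eq:normal}
\p_t\g\wedge\p_x\g+\p_x(\psi\circ\g)=0,
\end{equation}
which is the normal component of \eqref{eq:CDE}. The divergence theorem gives
\begin{equation}\label{eq:psi}
\psi(\g(x))=\frac1{2-\beta}\int y|y|^{-\beta}\,\frac{\Delta_y\g(x)\wedge\p_x\g(x+y)}{|\Delta_y\g(x)|^\beta}\,dy .
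\end{equation}
In particular, for a smooth family of embedded curves, $\psi\circ\g$ is smooth in $x$ and in the parameters.

\subsection{Functional setup}

Fix $s\geq\sigma>1+1/p$ with $\sigma\notin\ZZ$, and write $\mathcal D^M=\mathcal D^M_{\sigma,p}$. Let $E_M$ be the set of $\g_0\in\mathcal X^{s,p}$ that admit a patch solution on $[0,1/M]$ with values in $\mathcal D^M$.

\begin{lemma}\label{lem:closed}
The solutions with values in $\mathcal D^M$ have a common modulus of continuity in $L^1(\RR^2)$, and $E_M$ is closed in $\mathcal X^{s,p}$.
\end{lemma}

\begin{proof}
By (F1), every sequence in $\mathcal D^M$ has a subsequence whose parametrizations converge in $C^1$ to that of a domain in $\mathcal D^M$. Along it, the characteristic functions converge in $L^1$ and the stream functions converge uniformly. Hence $\mathcal D^M$ is compact in $L^1$, and $\oint\psi\,d\varphi$ is continuous on it and bounded by $C_M\|\nabla\varphi\|_{L^\infty}$.

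By \eqref{eq:weak}, solutions are uniformly Lipschitz in time for the dual norm of $C^1$. On the compact set $\mathcal D^M$ this norm defines the $L^1$ topology, which gives the first claim. The second follows from the Arzel\`a--Ascoli theorem and dominated convergence in \eqref{eq:weak}.
\end{proof}

\subsection{Derivation of the equation}

A \emph{reference family} is a smooth family $z(t,x)$, $0\leq t\leq T_0$, of embedded counterclockwise curves that enclose domains $\Omega_*(t)$ of constant area and satisfy $|\p_xz|=g(t)$. Let $\mathbf T$, $\mathbf N$ and $\kappa$ be the unit tangent, outer normal and curvature. Define
$$
Z(t,x,\eta)=z+\varrho\,\mathbf N,\qquad\text{where}\quad g\big(\varrho+\tfrac12\kappa\varrho^2\big)=\eta .
$$
There is $\delta_0>0$, depending only on the $C^2$ norm and arc-chord constant of $z$, such that $Z(t,\cdot)$ is a diffeomorphism from $\TT\times[-2\delta_0,2\delta_0]$ onto a tube around the curve. The choice of $\eta$ makes the area element equal to $dx\,d\eta$.

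We call $w\in C^1(\TT)$ \emph{admissible} if $\|w\|_\infty\leq\delta_0$ and $\|\p_xw\|_\infty\leq1$. We then write $\Omega[w]$ for the domain enclosed by $x\mapsto Z(t,x,w(x))$.

\begin{lemma}\label{lem:graph}
Given a reference family and $M$, there are $\delta_1,C>0$ with the following property. If $\Omega\in\mathcal D^M$ and $|\Omega\,\triangle\,\Omega_*(t)|\leq\delta_1$, then $\Omega=\Omega[w]$ with $w$ admissible and $\|w\|_{W^{\sigma,p}}\leq C$.
\end{lemma}

\begin{proof}
Suppose $\Omega_n\in\mathcal D^M$ and $|\Omega_n\triangle\Omega_*(t_n)|\to0$. Along a subsequence, $t_n\to t$ and the parametrizations $\g_n$ converge in $C^1$ to a regular parametrization of $\p\Omega_*(t)$. Write $\g_n=Z(t_n,x_n(\cdot),\eta_n(\cdot))$. Then $\eta_n\to0$ in $C^1$, $x_n$ converges in $C^1$ to a diffeomorphism, and both are bounded in $W^{\sigma,p}$. By (F2), $w_n=\eta_n\circ x_n^{-1}$ is admissible and bounded in $W^{\sigma,p}$ for large $n$. The lemma follows by contradiction.
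\end{proof}

\begin{proposition}\label{prop:eq}
There is a smooth function $b(t,x,a)$, depending only on the reference family, such that every patch solution of the form $\Omega[w(t)]$, with $w$ admissible, satisfies
\begin{equation}\label{eq:w}
\p_tw+\p_x\big(b(t,x,w)+\G[w]\big)=0
\end{equation}
in the sense of distributions, where
$$
\G[w](x)=\int\int_{w(x)}^{w(x+y)}\big|Z(t,x+y,\eta)-Z(t,x,w(x))\big|^{-\beta}\,d\eta\,dy .
$$
Moreover, $\p_xb(t,x,0)$ equals the left side of \eqref{eq:normal} evaluated on $z$.
\end{proposition}

\begin{proof}
The velocity $\p_tZ\circ Z^{-1}$ of the coordinates is divergence free. It has no net flux through $\p\Omega_*(t)$, because the area is constant. It therefore equals $-\nabla^\perp\Psi$ for a smooth function $\Psi$ on the tube.

In \eqref{eq:weak} take $\varphi(t,Z(t,x,\eta))=\phi(x)\zeta(\eta)$, where $\zeta\in C_c^\infty(-2\delta_0,2\delta_0)$ equals $1$ on $[-\delta_0,\delta_0]$. Then $\int_\Omega\varphi=\int\phi w\,dx+\text{const}$. Also $\p_t\varphi=\nabla^\perp\Psi\cdot\nabla\varphi$, so $\int_\Omega\p_t\varphi=\oint\Psi\,d\varphi$. Hence
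$$
\p_tw+\p_x\big[(\Psi+\psi)(t,Z(t,x,w))\big]=0 .
$$

For a constant $a$, let $\psi^a$ be the stream function of $\Omega[a]$. Comparing $\Omega[w]$ with $\Omega[a]$ for $a=w(x)$ gives $\psi(Z(x,a))=\psi^a(Z(x,a))+\G[w](x)$. We set $b(t,x,a)=(\Psi+\psi^a)(t,Z(t,x,a))$, which is smooth by \eqref{eq:psi}. The last claim follows from $\p_x(\Psi\circ z)=\p_tz\wedge\p_xz$.
\end{proof}

\subsection{Structure of the nonlocal term}

Put $\w=(w,\Delta_yw)$. For admissible $w$, this pair lies in the convex set of $(a,m)$ with $|a|\leq\delta_0$, $|a+ym|\leq\delta_0$ and $|m|\leq1$. Below, $\nabla$ is the gradient in $(a,m)$, and we usually omit the arguments $t,x,y$.

\begin{lemma}\label{lem:structure}
There are smooth functions $f(t,x,y,a,m)$ and $e(t,x,y,a,m)$ such that, for admissible $w$ and continuous $\phi$,
\begin{align}
\G[w]&=\int y|y|^{-\beta}f(\w)\,dy,\label{eq:f}\\
\int_\TT\phi\,\G[w]\,dx&=-\frac12\int_\TT\int|y|^{2-\beta}\,\nabla e(\w)\cdot(\phi,\Delta_y\phi)\,dy\,dx .\label{eq:e}
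\end{align}
They satisfy $f(a,0)=0$, $f_m(\w)=|\Delta_y\g|^{-\beta}$ with $\g=Z(t,x,w)$, and
\begin{equation}\label{eq:exmm}
|e_{xmm}|\lesssim|y|+|a| .
\end{equation}
\end{lemma}

\begin{proof}
The quotient
$$
Q(m_1,m_2)=\frac{Z(x+y,a+ym_2)-Z(x,a+ym_1)}{y}
$$
is smooth in all variables, including at $y=0$. It is bounded away from zero because $Z$ is bi-Lipschitz. Define
$$
f=\int_0^m|Q(0,m_2)|^{-\beta}dm_2,\qquad e=\int_0^m\int_{m_1}^m|Q(m_1,m_2)|^{-\beta}dm_2\,dm_1 .
$$
A change of variables gives \eqref{eq:f}, and the two properties of $f$ are immediate.

For \eqref{eq:e}, write $x'=x+y$, $a'=a+ym$ and $G(\eta,\eta')=|Z(x,\eta)-Z(x',\eta')|^{-\beta}$. Then
$$
|y|^{2-\beta}e=E:=\int_a^{a'}\int_\eta^{a'}G(\eta,\eta')\,d\eta'\,d\eta ,
$$
and, as a function of $(a,a')$,
$$
\p_aE=-\int_a^{a'}G(a,\eta')\,d\eta',\qquad\p_{a'}E=-\int_{a'}^{a}G(\eta,a')\,d\eta .
$$
With $a=w(x)$ and $a'=w(x')$, these are minus the integrands of $\G[w](x)$ and $\G[w](x')$. Symmetrizing in $(x,x')$ shows that the left side of \eqref{eq:e} equals $-\frac12\iint(\phi(x)\p_aE+\phi(x')\p_{a'}E)$. This is the right side, and all the integrals converge absolutely.

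Finally, at $y=a=0$ we have $Q=g\mathbf T+(m_2-m_1)g^{-1}\mathbf N$. Its length does not depend on $x$. Hence $e_x$ vanishes at $y=a=0$ for all $m$, and \eqref{eq:exmm} follows.
\end{proof}

\section{Existence of $C^{k-\alpha}$ patches}\label{sec:exist}

We use the following result, from \cite{Gan} for $\alpha\leq\frac12$ and from \cite{CCCGW} for $\alpha>\frac12$.

\begin{theorem}\label{thm:Hk}
Let $k\geq4$ be an integer. Every embedded $H^k$ curve is the initial curve of a solution of \eqref{eq:normal} on some interval $[0,T]$ whose $H^k$ norm and arc-chord constant are bounded.
\end{theorem}

Since $C^k\subset H^k\subset C^{k-1/2}$, this gives Theorem \ref{thm:exist} for $\alpha\geq\frac12$. In the rest of the section $\beta<1$, $k\geq5$ and $r=\frac{1-\beta}2$.

Take as reference a time-independent smooth curve that is $C^k$ close to the initial one. After shrinking $T$, the solution of Theorem \ref{thm:Hk} is an admissible graph. By (F2), $w\in L^\infty(0,T;H^k)$, and $w(0)\in C^k$.

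\subsection{The equation for the top derivative}

Let $\mathcal DF=\p_x\int\rho(y)|y|^{-\beta}F(x+y)\,dy$. This is a skew-adjoint Fourier multiplier whose symbol has order $\beta$.

\begin{lemma}
The function $F=\p_x^kw\in L^\infty(0,T;L^2)$ satisfies
\begin{equation}\label{eq:F}
\p_tF+U\p_xF+c\,\mathcal DF+qF=R,
\end{equation}
with real coefficients $U,c,q\in L^\infty(0,T;C^2)$ and with $R\in L^\infty(0,T;H^r)$.
\end{lemma}

\begin{proof}
Apply $\p_x^k$ to \eqref{eq:w} and use \eqref{eq:f}. In the sense of distributions,
$$
\p_x^{k+1}[f(\w)]=\nabla f(\w)\cdot\p_x^{k+1}\w+(k+1)\,\p_x[\nabla f(\w)]\cdot\p_x^k\w+R_y ,
$$
where $R_y$ contains at most $k-1$ derivatives on each factor $\w$.

The pair $\w$ is bounded in $H^{k-1}\subset C^{k-2}$ uniformly in $y$, and its $H^k$ norm is $O(1/|y|)$. Since $k\geq5$, each term of $\p_xR_y$ has at most one factor of order greater than $k-2$. Thus $\|R_y\|_{H^1}\lesssim1/|y|$, and $\int y|y|^{-\beta}R_y\,dy$ is bounded in $H^1$. The term $b(x,w)$ is expanded in the same way.

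The terms in which $F$ or $\p_xF$ is evaluated at $x$ make up $U\p_xF+qF$. With $H(x,y)=|\g(x+y)-\g(x)|^{-\beta}$, the remaining terms are
$$
\int H\,\p_xF(x+y)\,dy+(k+1)\int\p_xH\,F(x+y)\,dy .
$$
Put $c=|\p_x\g|^{-\beta}$. The kernel $H-c\rho(y)|y|^{-\beta}$ is periodic in $y$, and near $y=0$ it is $y|y|^{-\beta}$ times a $C^2$ function.

After one integration by parts, the last display is therefore $c\,\mathcal DF$ plus an integral operator applied to $F$, whose periodic kernel is $|y|^{-\beta}$ times a $C^1$ function. If $\mathcal K$ is such an operator, Schur's test gives
$$
\|\mathcal KF(\cdot+h)-\mathcal KF\|_2\lesssim|h|^{1-\beta}\|F\|_2 .
$$
Hence $\mathcal K$ maps $L^2$ to $H^r$.
\end{proof}

\subsection{Localized energy estimates}

Relative to the flow of $U$, waves of frequency $N$ travel a distance $O(N^{\beta-1})$ in unit time. We therefore estimate them in $L^2$ on intervals of that length.

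\begin{proof}[Proof of Theorem \ref{thm:exist} for $\alpha<\frac12$]
Let $F_N=P_NF$ be the Littlewood--Paley pieces of $F$, and let $\widetilde F_N$ be the sum of the $F_{N'}$ with $N/8\leq N'\leq8N$. Distances are measured on $\TT$.

\noindent\textbf{Step 1: the equation for $F_N$.}
Apply $P_N$ to \eqref{eq:F}. As the coefficients are $C^2$, the contribution of $F-\widetilde F_N$ is $O(N^{-1})$ in $L^2$. The commutator $[P_N,c]\mathcal D\widetilde F_N$ is $O(N^{\beta-1})$ in $L^2$. Hence
$$
\p_tF_N+U\p_xF_N+c\,\mathcal DF_N=\mathcal A_N\widetilde F_N+R_N,\qquad\|R_N\|_2\lesssim N^{-r}.
$$
Here $\mathcal A_N=-[P_N,U]\p_x-P_Nq$ has a kernel bounded by $CN\langle N(x-x')\rangle^{-10}$.

\noindent\textbf{Step 2: the weighted estimate.}
Let $\phi=\phi_{N,x_0}$ solve $\p_t\phi+U\p_x\phi=0$ with $\phi(0,x)=\langle N^{1-\beta}\sin\frac{x-x_0}2\rangle^{-1}$. The flow of $U$ is bi-Lipschitz, so
$$
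|\p_x\phi|\lesssim N^{1-\beta}\phi,\qquad\phi(x)\lesssim\langle N(x-x')\rangle\phi(x').
$$
Also $\phi_{N,x_0}\approx\phi_{N',x_0}$ when $N'\approx N$.

On $F_N$, the operator $\mathcal D$ is convolution with an odd kernel $\mathcal K_N$ satisfying $|\mathcal K_N(y)|\lesssim N^{1+\beta}\langle Ny\rangle^{-10}$. Therefore
$$
\int\phi^2cF_N\mathcal DF_N=\frac12\iint\mathcal K_N(x-x')\big[(\phi^2c)(x)-(\phi^2c)(x')\big]F_N(x)F_N(x')\,dx\,dx' .
$$
The bracket is at most $CN^{-\beta}\langle N(x-x')\rangle^3\phi(x)\phi(x')$. By Schur's test the integral is $O(\|\phi F_N\|_2^2)$. It follows that
$$
\frac d{dt}\|\phi_{N,x_0}F_N\|_2\lesssim\sum_{N/8\leq N'\leq8N}\|\phi_{N',x_0}F_{N'}\|_2+N^{-r}.
$$

\noindent\textbf{Step 3: conclusion.}
Since $F(0)$ is bounded and $\|\phi(0)\|_2\lesssim N^{-r}$, the initial values are $O(N^{-r})$. Apply Gronwall's inequality to the finite quantity
$$
\sup_{N,x_0}\ \min\{N,N_0\}^r\,\|\phi_{N,x_0}F_N\|_2
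$$
and let $N_0\to\infty$. This gives $\|\phi_{N,x_0}F_N\|_2\lesssim N^{-r}$ on $[0,T]$.

Given $(t,x)$, choose $x_0$ so that $\phi_{N,x_0}(t,x)=1$. The reproducing formula for $F_N$ yields
$$
|F_N(t,x)|\lesssim N^{1/2}\|\phi_{N,x_0}F_N\|_2\lesssim N^{\alpha}.
$$
Thus $w$, and with it the boundary, is bounded in $C^{k-\alpha}$.
\end{proof}

\section{Linear dispersion and focusing waves}\label{sec:linear}

From now on $0<\beta<2$ is arbitrary.

\subsection{The linearized equation}

\begin{lemma}\label{lem:ref}
Every smooth embedded curve $\g_*$ is, up to reparametrization, the initial curve of a reference family for which $\p_xb(t,x,0)=O(t^n)$ for every $n$, uniformly in $x$.
\end{lemma}

\begin{proof}
For a smooth family of embeddings, the right side of \eqref{eq:CDE} is smooth in $(t,x)$. Its $n$-th time derivative at $t=0$ depends only on the first $n$ time derivatives of the family. We can therefore solve \eqref{eq:CDE} recursively as a formal power series in $t$. Borel's lemma gives a smooth family for which the left side of \eqref{eq:normal} vanishes to infinite order at $t=0$.

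The integral of that expression over $\TT$ is the derivative of the area. A dilation by a factor $1+O(t^\infty)$ therefore makes the area constant. We then reparametrize with constant speed. Neither operation affects the vanishing to infinite order.
\end{proof}

Fix such a family. Implicit constants may depend on it and on the various exponents, but never on the large parameter $N$. By Lemma \ref{lem:structure}, the linear part of \eqref{eq:w} is $\p_t+\L$, where
$$
\L w=\p_x\Big(b_a(t,x,0)\,w+\int\frac{w(x+y)-w(x)}{|z(x+y)-z(x)|^\beta}\,dy\Big).
$$

\begin{lemma}\label{lem:L}
We have $\L=ic(t)\,\omega(D)+U(t,x)\p_x+\mathcal B(t)$, where $D=-i\p_x$, $c=g^{-\beta}$, $U$ is smooth and real, and $\mathcal B$ is uniformly bounded on $L^2$. The symbol $\omega$ is real and satisfies
\begin{equation}\label{eq:omega}
\omega''(K)=-c_\beta K^{\beta-2}+O(K^{-\infty})\quad\text{as }K\to+\infty,\qquad c_\beta>0,
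\end{equation}
and this expansion may be differentiated.
\end{lemma}

\begin{proof}
The speed is constant, so $\p_xz\cdot\p_x^2z=0$. Hence
$$
|z(x+y)-z(x)|^{-\beta}=c(t)\rho(y)|y|^{-\beta}+H_0(t,x,y),
$$
where $H_0$ is periodic in $y$, smooth away from $y=0$, and equal to $|y|^{2-\beta}$ times a smooth function near $y=0$. The operator
$$
\p_x\int H_0\,w(x+y)\,dy=\int(\p_xH_0-\p_yH_0)\,w(x+y)\,dy
$$
is bounded on $L^2$. The decomposition follows with $U=b_a(t,x,0)-\int H_0\,dy$ and
$$
\omega(K)=K\omega_0(K),\qquad\omega_0(K)=\int(\cos Ky-1)\rho(y)|y|^{-\beta}dy .
$$

The Fourier transform of $(1-\rho)y|y|^{-\beta}$ decays rapidly at infinity, with all its derivatives. Using the transform of the homogeneous function $y|y|^{-\beta}$, we get
$$
\omega_0'(K)=-2\Gamma(2-\beta)\sin(\pi\beta/2)\,K^{\beta-2}+O(K^{-\infty}),
$$
where $\Gamma$ here is Euler's function. Since $\omega''=2\omega_0'+K\omega_0''$, this proves \eqref{eq:omega} with $c_\beta=2\beta\,\Gamma(2-\beta)\sin(\pi\beta/2)$.
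\end{proof}

\subsection{Construction of the focusing wave}

Fix $0<d<\min\{\beta,1\}$ and $\epsilon>0$. For large $N$ set
\begin{equation}\label{eq:param}
J=\lfloor N^{d/2}\rfloor,\qquad\ell=J/N,\qquad\tau=N^{-\epsilon},\qquad T=\tau J^2N^{-\beta}.
\end{equation}
Note that $T\leq\tau$, $N\ell^2\leq1$ and $N^{\beta-2}\ell^{-2}=\tau/T$.

\begin{proposition}\label{prop:wave}
Let $t_0\in\{0,T\}$. For large $N$ there is a smooth real function $\Phi$ on $[0,T]\times\TT$, with spectrum in $N/2\leq|n|\leq3N$, such that for $t\in[0,T]$ and $1\leq q\leq\infty$,
\begin{subequations}
\begin{align}
\|\Phi(t)\|_2&\approx1,\label{eq:Pa}\\
\|\Phi(t)\|_\infty&\lesssim\min\Big\{J,\frac{T}{\tau|t-t_0|}\Big\},\label{eq:Pb}\\
\|\Phi(t_0)\|_q&\lesssim J^{1-2/q}\log N,\label{eq:Pc}\\
\|\p_t\Phi+\L\Phi\|_2&\lesssim\tau/T.\label{eq:Pd}
\end{align}
\end{subequations}
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1: rays.}
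For $x_0\in\RR$ and $K_0\in[N,2N]$, solve
\begin{equation}\label{eq:rays}
\dot X=c\,\omega'(K)+U(t,X),\quad\dot K=-\p_xU(t,X)K,\quad\dot S=c\big(K\omega'(K)-\omega(K)\big)
\end{equation}
with $(X,K,S)=(x_0,K_0,0)$ at $t=t_0$. Then $K=K_0(1+O(T))$. The variations $P=N\delta X$ and $Q=\delta K$ satisfy
$$
\dot P=cN\omega''(K)\,Q+\p_xU\,P,\qquad\dot Q=-\p_xU\,Q-\p_x^2U\,\frac KN\,P .
$$
The coefficients are $O(1+N^{\beta-1})$, and $T(1+N^{\beta-1})\leq2\tau$. So the fundamental matrix is within $O(\tau)$ of the identity. Integrating the first equation with $P(t_0)=0$, $Q(t_0)=1$, and using the sign in \eqref{eq:omega}, we obtain
\begin{equation}\label{eq:variation}
\frac{\p X}{\p x_0}=1+O(\tau),\qquad\frac{\p K}{\p K_0}=1+O(\tau),\qquad\Big|\frac{\p X}{\p K_0}\Big|\approx N^{\beta-2}|t-t_0| .
\end{equation}
For fixed $t\neq t_0$, the last derivative has constant sign.

Let $I=\lfloor1/(J\ell)\rfloor$, which is large because $d<1$. For $1\leq i\leq I$ and $1\leq j\leq J$, let $(X_{ij},K_{ij},S_{ij})$ be the ray with $x_0=2\pi i/I$ and $K_0=N+j/\ell$. We call the rays with the same $i$ a \emph{cluster}. By \eqref{eq:variation},
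\begin{equation}\label{eq:sep}
|K_{ij}-K_{ij'}|\geq\frac{|j-j'|}{2\ell},\qquad|X_{ij}-X_{ij'}|\approx|j-j'|\,\ell\,\frac{\tau|t-t_0|}{T}.
\end{equation}
Thus each cluster has diameter $O(\tau J\ell)$. By the first formula in \eqref{eq:variation}, different clusters stay at distance at least $J\ell$ on $\TT$.

\noindent\textbf{Step 2: packets.}
For a Schwartz profile $\zeta$, let $\Pi_{ij}[\zeta]$ be the $2\pi$-periodization of
$$
\zeta\Big(\frac{x-X_{ij}}\ell\Big)\,e^{\mathrm i(K_{ij}(x-X_{ij})+S_{ij})} ,\qquad \mathrm i=\sqrt{-1}.
$$
Its $n$-th Fourier coefficient has modulus $\frac\ell{2\pi}|\widehat\zeta(\ell(n-K_{ij}))|$.

Suppose the profiles $\zeta_{ij}$ range over a bounded subset of Schwartz space. Since $J$ is a positive power of $N$, each cluster is $O(N^{-\infty})$ outside its $J\ell/4$-neighborhood, and these neighborhoods are disjoint. Within a cluster, \eqref{eq:sep} and Cauchy--Schwarz give
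$$
\Big\|\sum_j\Pi_{ij}[\zeta_{ij}]\Big\|_2^2\lesssim\ell^2\sum_n\Big(\sum_j\langle\ell(n-K_{ij})\rangle^{-2}\Big)^2\lesssim J\ell .
$$
As $IJ\ell\approx1$, we conclude that
\begin{equation}\label{eq:orth}
\Big\|\sum_{i,j}\Pi_{ij}[\zeta_{ij}]\Big\|_2\lesssim1 .
\end{equation}

Now fix $\zeta\neq0$ with $\widehat\zeta\in C_c^\infty(-\frac14,\frac14)$, and define
$$
\Phi=\operatorname{Re}\sum_{i,j}\Pi_{ij}[\zeta].
$$
The complex sum has spectrum in $[N/2,3N]$. The packets of one cluster have disjoint spectra, and each has squared $L^2$ norm comparable to $\ell$. This proves \eqref{eq:Pa}.

Up to $O(N^{-\infty})$, $|\Phi(t,x)|\lesssim\sum_j\langle(x-X_{ij})/\ell\rangle^{-2}$, where $i$ is the nearest cluster. The second part of \eqref{eq:sep} then gives \eqref{eq:Pb}.

At $t=t_0$, the $i$-th cluster is the periodization of a function of modulus $|\zeta(\xi)\sum_{j=1}^Je^{\mathrm ij\xi}|$, where $\xi=(x-2\pi i/I)/\ell$. By the usual bound on the Dirichlet kernel, its $L^q$ norm is $O(\ell^{1/q}J^{1-1/q}\log N)$. Summing over clusters and using $I\ell\approx1/J$ gives \eqref{eq:Pc}.

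\noindent\textbf{Step 3: the error.}
Drop the indices $i,j$. A direct computation using \eqref{eq:rays} gives
$$
\big(\p_t+\mathrm ic\,\omega(D)+U\p_x\big)\Pi[\zeta]=\Pi[\zeta_1+\zeta_2+\zeta_3],
$$
where
\begin{align*}
\zeta_1(\xi)&=\ell^{-1}\big(U(X+\ell\xi)-U(X)\big)\zeta'(\xi),\\
\zeta_2(\xi)&=\mathrm iK\big(U(X+\ell\xi)-U(X)-\ell\xi\,\p_xU(X)\big)\zeta(\xi),\\
\widehat{\zeta_3}(\xi)&=\mathrm ic\big(\omega(K+\xi/\ell)-\omega(K)-\omega'(K)\xi/\ell\big)\widehat\zeta(\xi).
\end{align*}
By Taylor's formula and \eqref{eq:omega}, each Schwartz seminorm of these profiles is $O(1)$, $O(N\ell^2)$ and $O(N^{\beta-2}\ell^{-2})$, respectively. All three are $O(\tau/T)$. The operator $\L$ is real and $\|\mathcal B\Phi\|_2\lesssim1$, so \eqref{eq:Pd} follows from \eqref{eq:orth}.
\end{proof}

\section{Illposedness of $W^{s,p}$ patches}\label{sec:ill}

It remains to show that the focusing wave nearly solves \eqref{eq:w}, and that every rough solution with the same initial datum follows it. For smooth admissible $\bar w$, define the residual
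$$
R[\bar w]=\p_t\bar w+\p_x\big(b(t,x,\bar w)+\G[\bar w]\big).
$$

\subsection{Estimate of the residual}

\begin{lemma}\label{lem:res}
If $\bar w$ is admissible and has spectrum in $N/2\leq|n|\leq3N$, then
$$
\big\|R[\bar w]-\p_t\bar w-\L\bar w-\p_xb(t,\cdot,0)\big\|_2\lesssim N^{1+\beta}\|\bar w\|_\infty\|\bar w\|_2 .
$$
\end{lemma}

\begin{proof}
The quadratic remainder of $b$ contributes $O(N\|\bar w\|_\infty\|\bar w\|_2)$.

For $\G$, the function $f_2=f-mf_m(0,0)$ vanishes to second order at $(a,m)=0$, and so does $\p_xf_2$. With $\bar\w=(\bar w,\Delta_y\bar w)$, it follows that
$$
|\p_x[f_2(\bar\w)]|\lesssim|\bar\w|\,\big(|\bar\w|+|\p_x\bar\w|\big).
$$
Put $N_y=\min\{N,1/|y|\}$. Bernstein's inequality gives
$$
\|\bar\w\|_\infty\lesssim N_y\|\bar w\|_\infty,\qquad\|\bar\w\|_2+\|\p_x\bar\w\|_2\lesssim NN_y\|\bar w\|_2 .
$$
Since $\int|y|^{1-\beta}N_y^2\,dy\lesssim N^\beta$ for $0<\beta<2$, the claim follows from \eqref{eq:f}.
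\end{proof}

\subsection{A stability estimate}

The next estimate uses only one derivative of the true solution.

\begin{proposition}\label{prop:stab}
Let $w\in C([0,T];C^1)$ be an admissible solution of \eqref{eq:w}, let $\bar w$ be smooth and admissible, and put $v=w-\bar w$. Then, for almost every $t$,
\begin{multline}\label{eq:stab}
\frac d{dt}\|v\|_2^2\lesssim\|v\|_2^2+\|R[\bar w]\|_2\|v\|_2\\
+\int\big(\|w\|_\infty+\|\bar w\|_{C^1}+\|\Delta_y\p_x\bar w\|_\infty\big)\,\|v(\cdot+y)-v\|_2^2\,\frac{dy}{|y|^\beta}.
\end{multline}
\end{proposition}

\begin{proof}
By \eqref{eq:f}, $\G[w]$ is bounded. Hence $v\in L^\infty H^1$ and $\p_tv\in L^\infty H^{-1}$, which justifies
$$
\frac12\frac d{dt}\|v\|_2^2=\int\p_xv\,\big(b(w)-b(\bar w)\big)+\int\p_xv\,\big(\G[w]-\G[\bar w]\big)-\int R[\bar w]\,v .
$$

We begin with the nonlocal term. Let $\bv=(v,\Delta_yv)$. By \eqref{eq:e} with $\phi=\p_xv$, this term equals
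$$
-\frac12\int|y|^{2-\beta}\int_\TT\big(\nabla e(\bar\w+\bv)-\nabla e(\bar\w)\big)\cdot\p_x\bv\,dx\,dy .
$$
Fix $y\neq0$, and for $V\in\RR^2$ set
\begin{align*}
q(x,V)&=e(x,\bar\w(x)+V)-e(x,\bar\w(x))-\nabla e(x,\bar\w(x))\cdot V\\
&=\int_0^1(1-\xi)\,\nabla^2e(x,\bar\w(x)+\xi V)[V,V]\,d\xi .
\end{align*}
The inner integrand above is $\nabla_Vq(x,\bv)\cdot\p_x\bv$. The total derivative of $q(x,\bv(x))$ has zero integral over $\TT$, so the inner integral equals $-\int(\p_xq)(x,\bv(x))\,dx$. No derivative of $\bv$ remains.

Differentiating the second formula for $q$ and using \eqref{eq:exmm}, we find
$$
|(\p_xq)(x,\bv)|\lesssim(1+|\p_x\bar\w|)\,v^2+|v||\Delta_yv|+\big(|y|+|w|+|\bar w|+|\p_x\bar\w|\big)|\Delta_yv|^2 .
$$
Admissibility gives $|\p_x\bar\w|\lesssim1/|y|$, and $\|\Delta_yv\|_2\leq2\|v\|_2/|y|$. Therefore the first two terms, and the term $|y||\Delta_yv|^2$, contribute at most
$$
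C\|v\|_2^2\int|y|^{1-\beta}dy\lesssim\|v\|_2^2 .
$$
The other terms give the integral in \eqref{eq:stab}.

The same argument, with an antiderivative of $b$ in $a$ in place of $e$, bounds the local term by $C(1+\|\p_x\bar w\|_\infty)\|v\|_2^2$.
\end{proof}

\subsection{Proof of illposedness}

\begin{proof}[Proof of Theorem \ref{thm:ill}]
The hypotheses persist if $\sigma$ is decreased slightly, and this strengthens the conclusion. So we may assume $\sigma\notin\ZZ$. Every datum with a local $W^{\sigma,p}$ solution lies in $E_M$ for some integer $M$. By Lemma \ref{lem:closed}, it suffices to show that $E_M$ has empty interior.

Suppose not. Then the interior of $E_M$ contains a smooth curve $\g_*$. Fix the reference family given by Lemma \ref{lem:ref}, and write $\g_*=z(0,h_*(\cdot))$ with $h_*$ a smooth diffeomorphism of $\TT$.

\noindent\textbf{Step 1: choice of exponents.}
By \eqref{eq:gap}, there is $d\in(0,d_*)$ with $s-\sigma<d\,|\frac12-\frac1p|$. In particular $d<\min\{\beta,1\}$. We choose $\lambda$ close to $\nu+1$, and then $\epsilon>0$ small, so that
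\begin{equation}\label{eq:lambda}
\begin{aligned}
s+\epsilon&<\lambda<\sigma+d\big(\tfrac12-\tfrac1p\big)&&\text{if }p>2,\\
s-d\big(\tfrac1p-\tfrac12\big)&<\lambda<\sigma-\epsilon&&\text{if }p<2.
\end{aligned}
\end{equation}
We also need $r\in(1,r_0)$, with $r_0$ as in (F1), and $\mu>1$ such that
\begin{equation}\label{eq:mu}
\mu r>\lambda,\qquad\vartheta:=(\mu-1)(\beta-1)_+\leq\tfrac23,\qquad d+\vartheta<\lambda-1 .
\end{equation}

If $\beta\leq1$, then $\vartheta=0$ and $d<\nu$, so any large $\mu$ works once $\lambda$ is close to $\nu+1$.

If $\beta>1$, then $d<\frac23\nu$. We take $r$ close to $r_0$ and $\mu$ close to $(\nu+1)/r_0\geq1$. For $p>2$,
$$
\frac{\nu+1}{r_0}-1=\frac{s-\sigma}{\sigma}<\frac d2 .
$$
For $p<2$ we have $r_0>\frac32$ and $\nu>\frac1p$, and
$$
\frac{\nu+1}{r_0}-1=\frac{1/p-1/2}{r_0}<\frac1{3p}.
$$
In both cases $\mu$ can be chosen with $\vartheta<\min\{\frac12,\frac\nu3\}$. So \eqref{eq:mu} holds for $\lambda$ close enough to $\nu+1$.

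\noindent\textbf{Step 2: the approximate solution.}
Let $\Phi$ be given by Proposition \ref{prop:wave}, with $t_0=T$ if $p>2$ and $t_0=0$ if $p<2$. Put
$$
A=N^{-\lambda},\qquad\bar w=A\Phi,\qquad h(t)=\|\bar w(t)\|_\infty .
$$
By \eqref{eq:Pb} and \eqref{eq:mu}, $\|\bar w\|_{C^1}\lesssim NAJ\to0$, so $\bar w$ is admissible. Integrating \eqref{eq:Pb} gives
\begin{equation}\label{eq:inth}
N^{1+\beta}\int_0^Th\,dt\lesssim N^{1+\beta}A\,\frac T\tau\log N\leq N^{1+d-\lambda}\log N\to0 .
\end{equation}
We combine this with \eqref{eq:Pa}, \eqref{eq:Pd} and Lemma \ref{lem:res}. Since $T\leq N^{-\epsilon}$, Lemma \ref{lem:ref} shows that $\p_xb(t,x,0)=O(N^{-\infty})$ on $[0,T]$. Therefore
\begin{equation}\label{eq:intR}
\int_0^T\|R[\bar w]\|_2\,dt=o(A).
\end{equation}

The initial datum is small. By (F3), \eqref{eq:Pb} and \eqref{eq:Pc},
$$
\|\bar w(0)\|_{W^{s,p}}\lesssim
\begin{cases}
N^{s-\lambda+\epsilon}&\text{if }p>2,\\
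N^{s-\lambda-d(1/p-1/2)}\log N&\text{if }p<2,
\end{cases}
$$
and this tends to zero by \eqref{eq:lambda}. By (F2), the smooth curves $\g_N=Z(0,h_*,\bar w(0,h_*))$ converge to $\g_*$ in $\mathcal X^{s,p}$. So $\g_N\in E_M$ for large $N$.

Let $\Omega(t)$ be a corresponding solution with values in $\mathcal D^M$. Since $T\to0$, Lemmas \ref{lem:closed} and \ref{lem:graph} show that $\Omega(t)=\Omega[w(t)]$ on $[0,T]$, with $w$ admissible and
\begin{equation}\label{eq:apriori}
w(0)=\bar w(0),\qquad\sup_{[0,T]}\big(\|w\|_{W^{\sigma,p}}+\|w\|_{H^r}\big)\leq C ,
\end{equation}
where $C$ is independent of $N$. The function $w$ is continuous in time with values in $L^1$, hence in $C^1$ by (F1). It solves \eqref{eq:w} by Proposition \ref{prop:eq}.

\noindent\textbf{Step 3: the solution follows the wave.}
Let $v=w-\bar w$. We claim that
\begin{equation}\label{eq:follow}
\sup_{[0,T]}\|v\|_2=o(A).
\end{equation}
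Work on the maximal interval starting at $0$ on which $\|v\|_2\leq A$. Since $v$ is uniformly Lipschitz, there $\|v\|_\infty\lesssim A^{2/3}$, and so $\|w\|_\infty\lesssim N^{-2/3}$. Also
$$
\|\bar w\|_{C^1}+\|\Delta_y\p_x\bar w\|_\infty\lesssim Nh\min\{N,1/|y|\}.
$$
Put $\Lambda=N^\mu$ and $Y=(\|v\|_2^2+\Lambda^{-2r})^{1/2}$.

If $\beta<1$, the integral in \eqref{eq:stab} is at most $C\Theta\|v\|_2^2$, where $\Theta=1+N^{1+\beta}h$.

If $\beta\geq1$, we use Plancherel's theorem. The Fourier coefficients of $v$ and $w$ agree for $|n|>\Lambda$, so \eqref{eq:apriori} gives
$$
\int\|v(\cdot+y)-v\|_2^2\frac{dy}{|y|^\beta}\lesssim\sum_n\langle n\rangle^{\beta-1}\log(2+|n|)\,|\widehat v_n|^2\lesssim\Lambda^{\beta-1}(\log N)\,Y^2 .
$$
In this case we put $\Theta=1+\Lambda^{\beta-1}(\log N)(N^{-2/3}+N^2h)$.

In both cases, Proposition \ref{prop:stab} yields $Y'\lesssim\Theta Y+\|R[\bar w]\|_2$. When $\beta\geq1$ we have $\Lambda^{\beta-1}=N^{\vartheta+\beta-1}$ and $N^{\beta-1}T\leq N^{d-1}$. So, for every $\beta$, \eqref{eq:inth} and \eqref{eq:mu} give
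$$
\int_0^T\Theta\,dt\lesssim T+N^{\vartheta}\big(N^{d-5/3}+N^{1+d-\lambda}\big)\log^2N\to0 .
$$
Moreover $Y(0)=N^{-\mu r}=o(A)$. Gronwall's inequality and \eqref{eq:intR} give $Y=o(A)$. For large $N$ the maximal interval is therefore all of $[0,T]$, and \eqref{eq:follow} holds.

\noindent\textbf{Step 4: contradiction.}
By \eqref{eq:Pa} and \eqref{eq:follow}, $\int w(T)\Phi(T)\,dx\gtrsim A$. On the other hand, (F3) and \eqref{eq:apriori} bound this integral by $CN^{-\sigma}\|\Phi(T)\|_{p'}$. We apply \eqref{eq:Pc} if $p>2$ and \eqref{eq:Pb} if $p<2$, and obtain
$$
N^{-\lambda}\lesssim
\begin{cases}
N^{-\sigma-d(1/2-1/p)}\log N&\text{if }p>2,\\
N^{-\sigma+\epsilon}&\text{if }p<2.
\end{cases}
$$
For large $N$ this contradicts \eqref{eq:lambda}. Hence $E_M$ has empty interior, and the theorem is proved.
\end{proof}

\end{document}
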